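\documentclass[12pt]{amsart}
\usepackage{amssymb,mathrsfs,fullpage}

\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Cp}{\mathbb C_p}
\newcommand{\PP}{\mathbb P}
\newcommand{\Aff}{\mathbb A}
\newcommand{\pp}{\mathfrak p}
\newcommand{\scrX}{\mathscr X}
\newcommand{\Xsm}{\#\scrX_{\pp}^{\mathrm{sm}}(\F_{\pp})}
\newcommand{\defi}[1]{\textsf{#1}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\red}{red}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\slope}{sl}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ram}{Ram}
\DeclareMathOperator{\Tr}{Tr}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
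\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\begin{document}

\title[The Chabauty--Coleman bound for curves of large genus]{The Chabauty--Coleman bound for curves of large genus and a Castelnuovo--Severi inequality for $p$-adic logarithms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a curve of genus $g$ and Mordell--Weil rank $r$ over a number field $K$, with a proper regular model $\scrX$ at a prime $\pp\mid p$. Katz and Zureick-Brown showed that $\#X(K)\le\Xsm+2r$ if $r<g$, $p>2r+2$ and $p$ is unramified. We improve this when $g$ is large in terms of $r$, for every reduction type. The bound then holds at all odd unramified primes. For $p>2r+2$ the term $2r$ drops to $r+\lceil r/(\gamma-1)\rceil$, where $\gamma$ is the least degree of a map from $X$ to a curve of small genus, and the local form of this bound is optimal. For curves of large gonality the term drops to $r+1$, with no condition on $p$. The main tool is a Castelnuovo--Severi inequality for analytic functions with logarithmic singularities.
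\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth projective geometrically integral curve of genus $g\ge2$ over a number field $K$, let $J$ be its Jacobian, and put $r=\rank J(K)$. Fix a prime $\pp$ of $K$, with residue characteristic $p$ and absolute ramification index $e$. Chabauty \cite{Cha} proved that $X(K)$ is finite when $r<g$. Coleman \cite{Col} turned the proof into the bound $\#X(K)\le\#X(\F_\pp)+2g-2$ at unramified primes of good reduction with $p>2g$. Stoll made the second term depend on the rank.

\begin{theorem}[{\cite[Section 6]{Sto06}}]\label{T:stoll}
If $r<g$, $p>e+1$, and $X$ has good reduction at $\pp$, then
\[
\#X(K)\le\#X(\F_\pp)+2r+e\left\lfloor\frac{2r}{p-e-1}\right\rfloor .
\]
\end{theorem}

Lorenzini and Tucker \cite{LT} had extended Coleman's bound to bad reduction, using the smooth locus $\scrX_\pp^{\mathrm{sm}}$ of the special fiber of a proper regular model $\scrX$ over $\mathcal O_{K_\pp}$. Katz and Zureick-Brown did the same for Stoll's bound; see also \cite{AB}.

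\begin{theorem}[\cite{KZB}]\label{T:KZB}
If $r<g$, $p>2r+2$, and $p$ is unramified in $K$, then
\[
\#X(K)\le\Xsm+2r .
\]
\end{theorem}

\subsection{Main Result}

We show that both the term $2r$ and the condition on $p$ can be improved once the genus is large in terms of the rank.

\begin{theorem}\label{T:main}
For all $r\ge0$ and $e\ge1$ there is an integer $G=G(r,e)$ with the following property. Let $X/K$ be a curve of rank $r$ and genus $g>G$, let $\pp$ be a prime of ramification index $e$, and let $\scrX$ be a proper regular model of $X$ at $\pp$. Let $\gamma\ge2$ be the least degree of a nonconstant map from $X_{\overline K}$ to a curve of genus at most $G$.
\begin{itemize}
\item[(a)] If $p>2r+2e$, then $\displaystyle\#X(K)\le\Xsm+r+\left\lceil\frac r{\gamma-1}\right\rceil$.
\item[(b)] If $p>e+1$, then $\#X(K)\le\Xsm+2r$.
\item[(c)] If $\gamma>G$, then $\#X(K)\le\Xsm+r+1$, with no condition on $p$.
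\end{itemize}
One can take $G\le\exp\exp\big((e(r+2))^C\big)$ for an absolute constant $C$.
\end{theorem}

The number $G$ does not depend on $K$, on $p$, or on the reduction type. For $\gamma=2$, part (a) gives the bound of Theorem \ref{T:KZB}. For every other value of $\gamma$ it replaces $2r$ by at most $\lceil 3r/2\rceil$. A curve of genus at most $G$ has gonality at most $G+1$, so we also get the following.

\begin{corollary}
If $g>G(r,1)$, the bound of Theorem \ref{T:KZB} holds at every odd unramified prime. If $X_{\overline K}$ has gonality greater than $G(G+1)$, where $G=G(r,e)$, then
\[
\#X(K)\le\Xsm+r+1
\]
at every prime of ramification index $e$, including those above $2$.
\end{corollary}

\begin{remark}
Theorem \ref{T:main} is deduced from a statement over $K_\pp$, Theorem \ref{T:local}. In that statement the term $r+\lceil r/(\gamma-1)\rceil$ is optimal for all $r\ge1$ and $\gamma\ge2$ (Example \ref{E:sharp}), and part (b) fails if $g>G$ is weakened to $g>r$ (Example \ref{E:three}). We do not claim such examples for full Mordell--Weil groups, and we prove nothing new for $g\le G$.
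\end{remark}

\begin{remark}
At good primes, Stoll \cite[Theorem 6.6]{Sto06} replaces $2r$ by an invariant of the \emph{special} fiber, which equals $r$ if that fiber has gonality greater than $r+1$. The rank functions of \cite{KZB,AB} also read their information from the special fiber. Our hypotheses concern only the generic fiber, and they allow the reduction to be hyperelliptic or totally degenerate. The uniform bounds of \cite{Sto19,KRZB,DGH} are of another kind. They do not involve $\scrX$, but they grow with $g$ when $r$ is fixed.
\end{remark}

\subsection{New ideas -- double points of logarithmic curves}

We work with the relations among the rational points, instead of the differentials that annihilate them. If $\#X(K)\ge\Xsm+r+n$, there are $n$ independent principal divisors which are supported on $X(K)$ and have degree zero on each residue class. The logarithms of the corresponding functions are analytic outside some small discs. There they take each value a bounded number of times, as rational functions of small degree would.

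By the Castelnuovo--Severi inequality, two rational functions of small degree factor through a curve of small genus. Theorem \ref{T:CS} says that the same is true of the differentials of two logarithms $x,y$. Hence, if $n\ge2$, all the relations come from one map $X\to X'$, and the Riemann--Hurwitz formula counts them.

The classical inequality can be proved by counting the double points of the plane curve $(x,y)$. For logarithms the count has boundary terms, which measure how fast two sheets of this curve separate on approaching a disc. We bound these terms one at a time, starting with the sheets that are farthest apart. The terms already bounded show that, up to a small error, the sheets satisfy a differential equation $R(y',y'')=0$ of bounded degree. This bounds the next term.

\begin{remark}
Several ingredients are borrowed. Eliminating a transcendental function through its differential equation is the principle of Khovanskii's theory \cite{Kho}. The comparison of the slopes of a function and its derivative on an annulus is a form of the $p$-adic Rolle theorem used in \cite{Sto19,KRZB}, and potential theory on Berkovich curves was applied to Chabauty's method in \cite{KRZB}. We also use an auxiliary polynomial, as in transcendence theory, and Borel's growth lemma from Nevanlinna theory.
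\end{remark}

\subsection{Organization of the paper}

Section \ref{S:logs} states the local theorem, collects the analytic tools and constructs the logarithms. Section \ref{S:CS} proves the Castelnuovo--Severi inequality for them. Section \ref{S:count} deduces Theorem \ref{T:main}, and Section \ref{S:examples} contains the examples.

\section{Residue classes and logarithms}\label{S:logs}

\textbf{Some notation.} We normalize the valuation of $\Cp\supset K_\pp$ by $v(p)=e$ and put $\log|\cdot|=-v$. Thus $v(j)\le e\log_2j$ for every positive integer $j$. We write $\poly(q_1,q_2,\dots)$ for a quantity bounded by $(2+q_1+q_2+\cdots)^C$ with $C$ absolute. The length of an interval $I$ is $|I|$. Zeros and poles are counted with multiplicity.

\subsection{Models and Residue Classes}

Since $\scrX$ is proper and regular, there is a reduction map $\red\colon X(K_\pp)\to\scrX_\pp^{\mathrm{sm}}(\F_\pp)$. Its fibers are the \defi{residue classes}. Each class is the set of $K_\pp$-points of an open disc $\{v(t)>0\}$, and these discs are disjoint. The parameter $t$ can be centered at any point of the class, and $v(t)\ge1$ on the class \cite[Section 1]{LT}.

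The invariant $\gamma$ is unchanged by extension of algebraically closed fields. So Theorem \ref{T:main} follows from the next statement, applied to finite subsets of $X(K)$.

\begin{theorem}\label{T:local}
Let $X/K_\pp$ be a curve of genus $g>G(r,e)$ with a proper regular model, and let $S\subset X(K_\pp)$ be finite. Suppose that the classes $[P-P']$ with $P,P'\in S$ and $\red P=\red P'$ generate a group of rank at most $r$. Then, under the hypotheses (a), (b), (c) of Theorem \ref{T:main} respectively, $\#S-\#\red(S)$ is at most
\[
r+\left\lceil\frac r{\gamma-1}\right\rceil,\qquad 2r,\qquad r+1 .
\]
\end{theorem}

\subsection{Slopes}\label{ss:slopes}

Curves over $\Cp$ are regarded as Berkovich spaces. We recall some standard potential theory; see \cite{Thu} and \cite[Section 5]{BPR}. The \defi{mass} of a piecewise affine function at a point is the sum of its outgoing slopes. The function is \defi{subharmonic} if all its masses are nonnegative, and it then obeys the maximum principle.
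\begin{itemize}
\item[(i)] The masses of $\log|f|$ form the divisor of $f$. Pullback along a nonconstant map multiplies masses by local degrees.
\item[(ii)] The mass of a maximum at a point is at least the mass of any term that attains the maximum there.
\item[(iii)] The total mass on a compact domain is the sum of the slopes leaving the domain. Applying this to superlevel sets, we see that on a proper curve no slope exceeds the total negative mass in absolute value.
\item[(iv)] Let $\eta_\lambda\in\Aff^1$ be the boundary point of the disc $\{\log|z|<\lambda\}$. For $f$ analytic, $\max(\log|f|,\lambda)$ is subharmonic and has mass at least $1$ at each point of $f^{-1}(\eta_\lambda)$.
\end{itemize}

A point $\xi$ of type 3 lies on the skeleton of an annulus with parameter $t$, where $v(t(\xi))\notin\Q$. Every nonzero Laurent series has a unique dominant term at $\xi$. Let $f$ be nonconstant with constant term $c$, and put $\rad_\xi f=|f-c|_\xi$. This is the radius of the point $f(\xi)$. The dominant exponent of $f-c$ is $\pm\deg_\xi f$, where $\deg_\xi f$ is the local degree. Write $\theta=t\,d/dt$. Termwise differentiation gives $-v(\deg_\xi f)\le\log(|\theta f|_\xi/\rad_\xi f)\le0$, and so
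\begin{equation}\label{e:deriv}
-v(\deg_\xi f_1)\le\log\left|\frac{df_1}{df}\right|_\xi-\log\frac{\rad_\xi f_1}{\rad_\xi f}\le v(\deg_\xi f).
\end{equation}

\begin{lemma}\label{L:move}
Let $f$ be a nonconstant analytic function near a point $\xi$ of type 3, and put $\beta=\exp(-2v(\deg_\xi f))\rad_\xi f$. Let $P$ be a point above $\xi$ with values in a complete algebraically closed field $\Omega$. For $w\in\Omega$ with $|w|<\beta$ there is an $\Omega$-point $P^*$ above $\xi$ with $f(P^*)=f(P)+w$, such that every $f_1$ analytic near $\xi$ satisfies
\[
|f_1(P^*)-f_1(P)|\le|f_1|_\xi\frac{|w|}\beta,\qquad
\Big|f_1(P^*)-f_1(P)-w\frac{df_1}{df}(P)\Big|\le|f_1|_\xi\frac{|w|^2}{\beta^2}.
\]
\end{lemma}

\begin{proof}
The points $t=t(P)(1+u)$ with $|u|<1$ all lie above $\xi$. Put $c=\exp(-v(\deg_\xi f))$. The coefficients of $f-f(P)$ as a series in $u$ have size at most $\rad_\xi f$, and the linear one has size at least $c\rad_\xi f$. So $f-f(P)$ maps $\{|u|<c\}$ isomorphically onto a disc containing $\{|w|<\beta\}$. On the latter disc $f_1$ is a power series in $w$ bounded by $|f_1|_\xi$. Cauchy's estimates finish the proof.
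\end{proof}

For an open interval $I$, let $\mathcal A(I)$ be the annulus $\{v(t)\in I\}$, and let $\zeta(a)$ be the point of its skeleton with $v(t)=a$. Let $Y\to\mathcal A(I)$ be a finite cover and $f\ne0$ an analytic function on $Y$. We write $h_f(a)$ for the maximum of $\log|f|$ over the points above $\zeta(a)$. If the $c_j$ are the coefficients of the characteristic polynomial of $f$, then $h_f(a)=\max_j\frac1j\log|c_j|_{\zeta(a)}$. Thus $h_f$ is convex and piecewise affine.

Suppose that $a$ is irrational. A nonzero element $u$ of the completed algebraic closure of the residue field $\mathscr H(\zeta(a))$ has a \defi{slope} $\slope(u)\in\Q$, defined by $\log|u|\in\Q+\slope(u)a$. For the value of a function at a point of $Y$, this is the derivative of $\log|u|$ with respect to $a$. In particular, equal absolute values have equal derivatives at irrational $a$.

\begin{lemma}\label{L:rolle}
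Let $Y\to\mathcal A(I)$ have degree at most $d$, and let $f$ and $\theta f$ be analytic on $Y$. Suppose that the slopes of $h_f$ are nonzero and lie in $[-M,M]$, where $M\ge1$. Put $\epsilon=e\log_2(dM)$. Then $h_{\theta f}$ differs from $h_f$ by at most $\epsilon$, and on the middle third of $I$ we have
\[
\inf h_f'-6\epsilon/|I|\le h'_{\theta f}\le\sup h_f'+6\epsilon/|I| .
\]
\end{lemma}

\begin{proof}
By continuity it is enough to compare the two functions at irrational $a$. Above $\zeta(a)$ the local degree of $t$ is at most $d$, so \eqref{e:deriv} gives $h_{\theta f}\le h_f+\epsilon$. At a point realizing $h_f(a)$ the slope of $f$ is nonzero. Hence $\rad f=|f|$ and $\deg f\le dM$ there, and \eqref{e:deriv} gives $h_{\theta f}\ge h_f-\epsilon$. The last assertion follows from the convexity of $h_{\theta f}$.
\end{proof}

\subsection{Logarithms}\label{ss:logs}

Until the end of Section \ref{S:CS}, $X$ is a curve of genus $g\ge2$ over $\Cp$. We are given disjoint open discs $B_1,\dots,B_s\subset X$, each of the form $\{v(t)>0\}$. In $B_i$ we are given a set $S_i$ of $N_i+1\ge2$ points with $v(t)\ge1$, one of which is $t=0$. Put $S=\bigcup S_i$ and $N=\sum N_i$, so that $s\le N$.

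Let $\rho$ be the function on $X$ which equals $v(t)$ on each $B_i$ and vanishes elsewhere. Put
\[
W=\{\rho<1\},\qquad W_0=\{\rho<\tfrac12\},\qquad U_a=\{\rho\le a\}.
\]
The function $\rho$ is subharmonic on the connected open set $W$. We write $\mathcal A_i(I)$ and $\zeta_i(a)$ for the annuli and skeleton points in $B_i$.

\begin{definition}
A \defi{logarithm} is an analytic function $f$ on $W$ such that $df$ extends to a rational differential on $X$ whose poles are simple and lie in $S$.
\end{definition}

\begin{lemma}\label{L:exist}
Let $u$ be a rational function whose divisor is supported on $S$ and has degree zero on each $S_i$. Then $du/u$ is the differential of a logarithm.
\end{lemma}

\begin{proof}
The function $\log|u|$ is harmonic on $W$ and constant on each annulus $\mathcal A_i((0,1))$. So it is constant, and we may assume that $|u|=1$ on $W$. The open set $u(W)$ then cannot contain $\eta_0$. Being connected, it lies in a single residue disc. After scaling, $|u-1|<1$ on $W$, and the series for $\log u$ converges.
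\end{proof}

\begin{lemma}\label{L:valence}
There is an integer $d$ with $N\le d\le\poly(e,N)$, equal to $N$ if $p\ge N+2e$, such that every nonconstant logarithm $f$ has the following properties.
\begin{itemize}
\item[(1)] Each fiber of $f\colon W_0\to\Aff^1$ has at most $d$ points, counted with local degrees.
\item[(2)] The differential $df$ has a pole, and it has at most $\poly(e,N)$ zeros outside $U_{1/6}$.
\end{itemize}
\end{lemma}

\begin{proof}
The residues $c_P=\Res_Pdf$ sum to zero over $S_i$, because $df$ is exact on an annulus surrounding $S_i$. On that annulus, $f-\sum_{P\in S_i}c_P\log(1-t(P)/t)$ has no negative powers of $t$. So for $j\ge1$ the coefficient of $t^{-j}$ in $f$ is $-b_j/j$, where $b_j=\sum_{P\in S_i}c_Pt(P)^j$. If $df$ had no pole, $f$ would extend to $X$ and be constant.

The $b_j$ satisfy a linear recurrence of order $N_i$ whose characteristic roots have valuation at least $1$. Hence $v(b_j)-j$ attains its minimum at some $j_0\le N_i$. Suppose that $t^{-j}$ gives the dominant term of $f$ at $\zeta_i(a)$, where $a<\frac12$. Comparison with $t^{-j_0}$ gives $(j-N_i)(1-a)\le v(j)$. Therefore
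\[
j\le N_i\qquad\text{or}\qquad 0<j-N_i<2v(j).
\]
This bounds $j$ by $\poly(e,N)$. If $p\ge N+2e$ the second case cannot occur, since $p^l-N\ge2el$ for all $l\ge1$. Let $d$ be the sum over $i$ of the largest $j$ allowed. By (i) and (iii), $f$ has at most $d$ zeros on each $U_a$ with $a<\frac12$. This applies to $f-c$ for all $c\in\Cp$, and (1) follows by density of the $\Cp$-points.

For (2), apply Lemma \ref{L:rolle} on $\mathcal A_i((0,\frac12))$ to $f$ minus its constant term. The slopes of $\log|\theta f|$ on $(\frac16,\frac13)$ are bounded by $\poly(e,N)$. They count the poles minus the zeros of $\theta f$ in the enclosed disc, and there are at most $N_i$ poles.
\end{proof}

\section{A Castelnuovo--Severi inequality for logarithms}\label{S:CS}

This section is devoted to the following theorem.

\begin{theorem}\label{T:CS}
There is a number $G_0(e,N)\le\exp\exp\poly(e,N)$ with the following property. Let $L$ be a vector space of logarithms which contains the constants and has dimension at least $3$. Then there is a finite map of curves $\pi\colon X\to X'$ with
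\[
\deg\pi\le\poly(e,N),\qquad g(X')\le G_0(e,N),
\]
such that $df$ is pulled back from $X'$ for every $f\in L$. If $g>G_0(e,N)$, then $\pi$ is ramified at some $\Cp$-point of $U_{1/6}$.
\end{theorem}

Fix logarithms $x,y$ such that $1,x,y$ are linearly independent, and write $\partial=d/dx$.

\subsection{The curve of pairs}

Consider the curve of pairs $(P,P')\in W_0\times W_0$ with $x(P)=x(P')$. It carries two projections $p_1,p_2$ and the function
\[
\delta=y\circ p_1-y\circ p_2 .
\]
Let $Z$ be the normalization of the union of those irreducible components on which $\delta$ is not identically zero. Our aim is to bound the number of zeros of $\delta$ on $Z$, away from its ends.

The function $\rho_Z=\max(\rho\circ p_1,\rho\circ p_2)$ is subharmonic, and $Z_a=\{\rho_Z\le a\}$ is compact for $a<\frac12$. By Lemma \ref{L:valence}, the fibers of $p_1$ and $p_2$ have degree at most $d$. So by (iii) the total mass of $\rho_Z$ is at most $2sd$. As masses are integers, there is an open interval $I_0\subset(\frac16,\frac13)$ with $1/|I_0|\le\poly(e,N)$ such that $\rho_Z$ is harmonic on $\rho_Z^{-1}(I_0)$.

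Let $Y_0$ be a connected component of $\rho_Z^{-1}(I_0)$. One of the subharmonic functions $\rho\circ p_l-\rho_Z\le0$ vanishes somewhere on $Y_0$, hence everywhere. For this $l$, the map $p_l$ is proper from $Y_0$ to one of the annuli $\mathcal A_i(I_0)$. So it is a finite cover of degree at most $d$. For an open interval $I\subset I_0$, a \defi{piece over $I$} is a nonempty open and closed subset of some $Y_0\cap\rho_Z^{-1}(I)$. It is a finite cover of $\mathcal A_i(I)$.

Let $b\le2sd$ be the sum of the degrees of the covers $Y_0$. For $a\in I_0$, list the values of $\log|\delta|$ at their points above the $\zeta_i(a)$, repeated according to local degree, as
\[
\lambda_1(a)\ge\dots\ge\lambda_b(a).
\]
Put $T_j=\lambda_1+\dots+\lambda_j$, and set $\lambda_0=+\infty$ and $\lambda_{b+1}=-\infty$.

\begin{lemma}\label{L:convex}
The functions $T_j$ are piecewise affine, convex and nondecreasing. Let $a\in I_0$ be irrational. Then $\delta$ has $T_b'(a)$ zeros on $Z_a$. If $\lambda_j(a)>\lambda>\lambda_{j+1}(a)$, then $Z_a\cap\delta^{-1}(\eta_\lambda)$ has at most $T_j'(a)$ points.
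\end{lemma}

\begin{proof}
For a single cover, the Newton polygon of the characteristic polynomial of $\delta$ expresses $T_j$ as a maximum of convex combinations of the convex functions $\log|c_l|_{\zeta(a)}$. In general $T_j$ is a maximum of sums of such functions. This proves that it is convex and piecewise affine.

At a boundary point of $Z_a$, the outward slope of $\log|\delta|$ is its derivative in $a$ times the local degree of the cover. The two counts now follow from (i), (iii) and (iv). The same argument gives $T_j'(a)\ge0$ whenever $\lambda_j(a)>\lambda_{j+1}(a)$. Between two consecutive such indices, $T_j'(a)$ is affine in $j$, because equal values have equal slopes. So $T_j'\ge0$ for all $j$.
\end{proof}

\subsection{Averaging}

In this subsection and the next two, we fix an irrational $\alpha\in I_0$ and real numbers $\lambda$ and $m$ such that
\begin{equation}\label{e:hyp}
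\#\big(Z_\alpha\cap\delta^{-1}(\eta_\lambda)\big)\le m .
\end{equation}
Let $F\subset\Aff^1$ consist of the images under $x$ of these points and of the points $\zeta_i(\alpha)$. It has at most $m+s$ elements, all of type 2 or 3.

The derivatives of $y$ may have poles at the zeros of $dx$, whose number grows with $g$. We remove these poles by averaging over nearby sheets.

\begin{lemma}\label{L:average}
There are a set $E\subset W_0$ of at most $\poly(e,N,m)$ points, with $x(E\cap U_\alpha)\subset F$, and a function $\bar y$ on $W_0\setminus E$, such that $\bar y$, $\partial\bar y$ and $\partial^2\bar y$ are analytic and
\begin{equation}\label{e:error}
\log|\partial^j(y-\bar y)|_\xi\le\lambda-j\log\rad_\xi x+3e\log_2d\qquad(j=0,1,2)
\end{equation}
at every point $\xi\in W_0\setminus E$ of type 3.
\end{lemma}

\begin{proof}
Let $E$ consist of $U_\alpha\cap x^{-1}(F)$ and the zeros of $dx$ in $W_0\setminus U_\alpha$. Lemma \ref{L:valence} bounds its size. Outside $U_\alpha$, put $\bar y=y$.

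The map $x\colon U_\alpha\setminus E\to\Aff^1\setminus F$ is finite and flat, of degree at most $d$. On its fiber product with itself, $\delta$ omits $\eta_\lambda$. So the equivalence relation $\log|\delta|<\lambda$ is open and closed in the fiber product, and it is finite flat over $U_\alpha\setminus E$. Let $\bar y(P)$ be the mean of $y$ over the class of $P$, that is, the trace of $y\circ p_2$ divided by the degree. This function is analytic, and $\log|y-\bar y|\le\lambda+e\log_2d$.

Near any $\Cp$-point, two points with the same value of $x$ are equivalent. So $\bar y$ is locally an analytic function of $x$, and its derivatives have no poles. The estimates for $j=1,2$ follow from \eqref{e:deriv}.
\end{proof}

\subsection{An auxiliary polynomial}

\begin{proposition}\label{P:aux}
Let $\xi\in W_0$ be of type 3. There is a nonzero $R\in\Cp[u_1,u_2]$ of degree at most $\poly(e,N,m)$ with the following property. For every point $P$ above $\xi$, with values in a complete algebraically closed field $\Omega$, there is a zero $(q_1,q_2)\in\Omega^2$ of $R$ such that
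\[
\log|q_j-\partial^jy(P)|\le\lambda-j\log\rad_\xi x+\poly(e,N)\qquad(j=1,2).
\]
\end{proposition}

\begin{proof}
Let $\Gamma\subset\PP^1$ be the tree spanned by $F$, $x(\xi)$ and $\infty$. For $P\in U_\alpha$, let $\sigma(P)$ be the radius of the retraction of $x(P)$ to $\Gamma$. Extend $\sigma$ to $X$ by making it constant on each disc $B_i\cap\{\rho\ge\alpha\}$. On $\Gamma$ the logarithm of the radius has slope $1$ toward $\infty$, and $\Gamma$ has at most $m+s+2$ leaves. By Lemma \ref{L:valence}(1), the absolute values of the masses of $\log\sigma$ therefore sum to at most $\poly(e,N,m)$. Moreover
\begin{equation}\label{e:sigma}
\log\sigma(\xi)\ge\log\rad_\xi x-d .
\end{equation}
Indeed, $\sigma(\xi)=\rad_\xi x$ if $\xi\in U_\alpha$. Otherwise $\xi$ lies in some $\mathcal A_i((\alpha,\frac12))$, where $x$ minus its constant term has slopes at most $d$.

Put $\nu=\exp(\lambda+3e\log_2d+2)$. The functions $\partial y$ and $\partial^2y$ are rational on $X$. To a point of $X$ we attach the closed polydisc with center $(\partial y,\partial^2y)$ and radii $(\nu/\sigma,\nu/\sigma^2)$, with one exception. On each of the finitely many components $V$ of $U_\alpha\setminus x^{-1}(\Gamma)$ that contain a zero of $dx$, we use the center $(\partial\bar y,\partial^2\bar y)$.

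The two centers give the same polydisc outside a compact subset of $V$. To see this, note that $V$ is finite over an open disc $\{|x-c|<\sigma\}$. Consider a closed annulus $\{\sigma_1\le|x-c|\le\sigma_2\}$ with type 3 boundary, where $\sigma/2<\sigma_1<\sigma_2<\sigma$ and $\sigma_1$ is so large that the annulus contains no critical value. On its preimage in $V$ the functions $\partial^j(y-\bar y)$ are analytic. They are bounded by $\nu/\sigma^j$ there, by \eqref{e:error} and the maximum principle.

For a nonzero polynomial $R$ of degree at most $k$, let $\Phi_R$ be the logarithm of the supremum norm of $R$ on this varying polydisc. Write $R_{ij}$ for the Taylor coefficients of $R$ at the center. Then
\[
\Phi_R=\max_{i,j}\big(\log|R_{ij}|+(i+j)\log\nu-(i+2j)\log\sigma\big).
\]
By the previous paragraph, every point of $X$ has a neighborhood on which $\Phi_R$ has this form with the $R_{ij}$ meromorphic. Poles arise only from poles of $\partial y$ and $\partial^2y$ outside $U_\alpha$, and by Lemma \ref{L:valence}(2) there are at most $\poly(e,N)$ of these. By (i) and (ii), the total negative mass of $\Phi_R$ is at most $kA$, for an integer $1\le A\le\poly(e,N,m)$ independent of $k$ and $R$. By (iii), all slopes of $\Phi_R$ lie in $[-kA,kA]$.

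Now take $k=4A$, so that $\binom{k+2}2>2kA+1$. We can choose $R\ne0$ such that the Laurent series of $R_{00}=R(\partial y,\partial^2y)$ at $\xi$ has no terms with exponent in $[-kA,kA]$. Then $\Phi_R$ cannot agree with $\log|R_{00}|$ near $\xi$. So the constant term of $R$ is not strictly dominant on the polydisc at $\xi$, and $R$ has a zero in the polydisc with twice the radii. Together with \eqref{e:sigma}, this proves the proposition.
\end{proof}

\subsection{Slope bounds}

We show next that two sheets at distance at least about $\exp\lambda$ cannot separate quickly.

\begin{proposition}\label{P:slope}
Let $Y$ be a piece over $I$, and let $h=h_\delta$ on $Y$. If $h\ge\lambda-1$ and $h'\ge M$ on $I$, then $M\le\poly(e,N,m,1/|I|)$.
\end{proposition}

\begin{proof}
By symmetry we may assume that the covering map $Y\to\mathcal A_i(I)$ is $p_1$. We regard functions on the annulus as functions on $Y$. Put $\phi=\partial y$ and $\psi=\partial^2y=\theta\phi/\theta x$. Let $A=\poly(e,N,m,1/|I|)$ be sufficiently large; in particular it is to dominate all the polynomial bounds met below. We assume $M\ge A^{10}$ and derive a contradiction.

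\emph{Step 1: normalization.} We shrink $I$ a few times, each time by a polynomial factor, and restrict $Y$ accordingly. First arrange that $p_2(Y)$ avoids $E$ and that $\theta x$ has no zeros on the annulus. For every constant $c$ we have $\phi-c=\theta(y-cx)/\theta x$. By Lemma \ref{L:valence}(2), the slopes of $\phi-c$ are therefore polynomially bounded. By Lemma \ref{L:rolle}, so are those of $\theta\phi$ on the middle third. Shrinking again, we may assume that $\theta\phi$ has no zeros.

Replacing $y$ by $y-c_1x-c_0$ does not change $\delta$, so we may assume that $\phi$ and $y$ have no constant term on the annulus. We may also scale $x$ and $y$, shifting $\lambda$ along with $h$. We do this so that $|\theta x|=|\phi|=1$ at one point of the skeleton. Using \eqref{e:deriv} and $\theta y=\phi\,\theta x$, we now have $|I|\ge1/A$, and the logarithms of
\[
\rad x,\quad|\theta x|,\quad|y|,\quad|\phi|,\quad|\theta\phi|,\quad|\psi|
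\]
at $\zeta_i(a)$ lie in $[-A,A]$ for $a\in I$, as do their slopes.

It follows that $h\le A$ on $I$. Indeed, let $a$ be irrational, and take a point realizing $h(a)$. There $\delta$ has slope at least $M$, while $y\circ p_2$ has slope at most $d^2$. So $|\delta|\ne|y\circ p_2|$, which forces $|\delta|\le|y\circ p_1|$.

\emph{Step 2: an interval on which the slope is nearly constant.} Start at the left end $a_0$ of the middle third of $I$. Using right derivatives, put $a_{l+1}=a_l+h'(a_l)^{-1/2}$, and stop when $h'(a_{l+1})\le2h'(a_l)$. The total distance traveled is less than $4M^{-1/2}<|I|/3$. Since $h'$ is bounded on compact sets, the process stops. We obtain a number $M_1\ge M$ and an interval $I_1$ of length $M_1^{-1/2}$, inside the middle third of $I$, on which $M_1\le h'\le2M_1$.

Let $I_2$ be the middle third of $I_1$, and put $H=M_1^{1/2}/4$. On $I_2$ we have $h\ge\lambda-1+M_1^{1/2}/3$ and $h\le A-M_1|I|/3$. Hence
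\begin{equation}\label{e:window}
\lambda+H\le h\le-H\qquad\text{on }I_2 .
\end{equation}
Because $M_1\ge A^{10}$, any quantity of size $O(A\log M_1)$ is $o(H)$ as $A\to\infty$. All the errors below are of this size.

\emph{Step 3: differentiating twice.} On $Y$ put $\bar\delta=y\circ p_1-\bar y\circ p_2$ and
\[
\tau=\partial^2\bar\delta-\frac{d\psi}{d\phi}\,\partial\bar\delta=\frac{\psi}{\theta x}\;\theta\!\left(\frac{\theta\bar\delta}{\theta\phi}\right).
\]
By Lemma \ref{L:average}, $\bar\delta$ and its first two derivatives are analytic. By \eqref{e:error} and \eqref{e:window}, $h_{\bar\delta}=h$ on $I_2$. Apply Lemma \ref{L:rolle} to $\bar\delta$, and then to $\theta\bar\delta/\theta\phi$. Each application changes the bounds for the slopes by $O(AM_1^{1/2}\log M_1)=o(M_1)$. So on the middle ninth of $I_2$ we have $h_\tau=h+o(H)$ and $h_\tau'\ge M_1/2$.

Fix an irrational $a$ in this interval and a point $z\in Y$ realizing $h_\tau(a)$. From now on $h$ means $h(a)$. At $z$,
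\begin{equation}\label{e:tau}
\log|\tau|=h+o(H),\qquad\slope(\tau)\ge M_1/2,\qquad\log|\partial\bar\delta|\le h+o(H).
\end{equation}

\emph{Step 4: comparison with an algebraic curve.} Let $\Omega$ be the completed algebraic closure of $\mathscr H(z)$, and let $P_1,P_2\in X(\Omega)$ be the two projections of $z$. Apply Lemma \ref{L:move} at $P_1$, with $f=\phi$, $f_1=\psi$ and $w=-\partial\bar\delta(z)$. It gives a point $P^*$ above $\zeta_i(a)$ with
\[
\phi(P^*)=\partial\bar y(P_2),\qquad\log\big|\psi(P^*)-\partial^2\bar y(P_2)-\tau(z)\big|\le2h+o(H).
\]
Since $h\le-H$, it follows that $|\psi(P^*)-\partial^2\bar y(P_2)|=|\tau(z)|$.

Let $R$ be the product of the polynomials that Proposition \ref{P:aux} attaches to $p_1(z)$ and $p_2(z)$. Its degree is at most $A$. The radius of $x$ is the same at these two points. So by Proposition \ref{P:aux} and \eqref{e:error}, $R$ has zeros $Q_1,Q_2\in\Omega^2$ within $\exp(\lambda+o(H))$ of
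\[
\big(\phi(P^*),\psi(P^*)\big)\qquad\text{and}\qquad\big(\partial\bar y(P_2),\partial^2\bar y(P_2)\big)
\]
respectively. Here $\lambda\le h-H\le-2H$.

The coordinates of $Q_1$ have absolute values $|\phi|$ and $|\psi|$ at $\zeta_i(a)$. The first has nonzero slope, because $\phi$ has no constant term. So $Q_1$ lies above a type 3 point of the reduced curve $R=0$, at which $u_1$ has radius $|\phi|$ and local degree at most $A$. By Lemma \ref{L:move}, we can move $Q_1$ along this curve until it has the same first coordinate $q$ as $Q_2$. Its second coordinate changes by at most $\exp(\lambda+o(H))$, which is less than $|\tau(z)|$. The second coordinates of $Q_1$ and $Q_2$ then differ by an element $\tau'$ with $|\tau'|=|\tau(z)|$.

The resultant in $u_2$ of $R(u_1,u_2)$ and $R(u_1,u_2+u_3)$ is a nonzero polynomial in $\Cp[u_1,u_3]$ of degree at most $2A^2$. It vanishes at $(q,\tau')$, so two of its monomials have the same absolute value there. This gives a nontrivial relation
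\[
j_1\slope(q)+j_2\slope(\tau')=0
\]
with integers $j_1,j_2\in[-2A^2,2A^2]$. Since $\slope(q)$ is nonzero and lies in $[-A,A]$, we get $\slope(\tau')\le2A^3$. This contradicts \eqref{e:tau}.
\end{proof}

\subsection{Counting double points}

\begin{proposition}\label{P:double}
The function $\delta$ has at most $\exp\exp\poly(e,N)$ zeros on $Z_{1/6}$.
\end{proposition}

\begin{proof}
Choose irrational numbers $a_0>a_1>\dots>a_b$ in $I_0$, in arithmetic progression with a rational step $w$ such that $1/w\le\poly(e,N)$. Put $m_j=T_j'(a_j)$. Then $m_0=0$, and by Lemma \ref{L:convex} the number of zeros is at most $m_b$. Since $b\le\poly(e,N)$, it suffices to prove that
\[
m_{j+1}\le\poly(e,N,m_j)\qquad(0\le j<b).
\]

Put $m=m_j$ and $M=m_{j+1}-m$. We may assume that $M>2m$. By Lemma \ref{L:convex}, on $[a_{j+1},a_j]$ we have $\lambda_{j+1}'\ge M$, and also $\lambda_j'\le m$ if $j\ge1$. Let $a^*$ be the midpoint of this interval. For $a\in[a_{j+1},a^*]$ we get
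\[
\lambda_j(a)\ge\lambda_{j+1}(a_j)-mw\ge\lambda_{j+1}(a^*)+(M/2-m)w>\lambda_{j+1}(a^*).
\]
So there is a constant $\mu$ with $\lambda_{j+1}<\mu<\lambda_j$ on $[a_{j+1},a^*]$.

Take $\alpha=a_{j+1}$, and choose $\lambda<\mu$ with $\lambda_{j+1}(\alpha)<\lambda<\lambda_{j+1}(\alpha)+1$. By Lemma \ref{L:convex}, hypothesis \eqref{e:hyp} holds, and $Z_{a^*}\cap\delta^{-1}(\eta_\mu)$ has at most $m$ points. Choose an open interval $I\subset(\alpha,a^*)$ of length at least $w/(2m+2)$ such that $\rho_Z^{-1}(I)$ avoids these points.

On each connected component of $\rho_Z^{-1}(I)$, the inequality $\log|\delta|<\mu$ holds everywhere or nowhere. So on $I$ the function $\lambda_{j+1}$ is the maximum of the functions $h_\delta$ of the components where it holds. Choose such a component attaining the maximum at an irrational point in the left half of $I$. By convexity, it has $h_\delta'\ge M$ and $h_\delta\ge\lambda-1$ on the right half of $I$. Proposition \ref{P:slope} gives $M\le\poly(e,N,m)$.
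\end{proof}

\begin{proof}[Proof of Theorem \ref{T:CS}]
Fix a nonconstant $x\in L$. For a zero $P\in U_{1/6}$ of $dx$, let $L_P\subset L$ be the subspace of elements which are analytic functions of $x$ near $P$. Call $P$ \defi{good} if $L_P=L$. Choose $y\in L$ outside the span of $1,x$ and outside the finitely many proper subspaces $L_P$.

If $P$ is not good, then some branch of the curve of pairs through $(P,P)$ has $\delta\not\equiv0$. So $P$ gives a zero of $\delta$ on $Z_{1/6}$. Each zero of $dx$ in $W_0$ has order less than $d$. By Proposition \ref{P:double} and Lemma \ref{L:valence}(2), the zeros of $dx$ on $X$ other than the good ones have total order at most $2G_0-2$, for a suitable $G_0\le\exp\exp\poly(e,N)$. In particular, there is a good zero if $g>G_0$.

Let $X'$ be the curve whose function field is generated by the rational functions $\partial^jf$, for $f\in L$ and $j\ge1$. This field contains the nonconstant function $\phi=\partial y$. Hence $dx=d\phi/\partial\phi$ is the pullback of a differential $\omega$ on $X'$, and each $df=(\partial f)\,dx$ is a pullback as well.

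Write $e_P$ for the ramification index of $\pi\colon X\to X'$ at $P$. Near a good zero $P$, every function on $X'$ is a meromorphic function of $x$. Therefore
\[
e_P\ge1+\ord_Pdx=e_P\,(1+\ord_{\pi(P)}\omega).
\]
So $\pi$ is ramified at $P$, and $\omega$ does not vanish at $\pi(P)$. Every zero of $\omega$ thus lies below a zero of $dx$ which is not good and has at least the same order. Hence $g(X')\le G_0$.

Finally, let $Q$ be a pole of $\omega$. The points $P$ above $Q$ are simple poles of $dx$, so $c=\phi(Q)$ is finite and
\[
e_P\le\ord_P(\phi-c)=1+\ord_Pd(y-cx).
\]
Summing over $P$ and using Lemma \ref{L:valence}(2) gives $\deg\pi\le\poly(e,N)$.
\end{proof}

\section{Bounding the number of relations}\label{S:count}

We now prove Theorem \ref{T:local}, and with it Theorem \ref{T:main}. Let $G(r,e)$ be an integer which dominates both bounds of Theorem \ref{T:CS} for all $N\le2r+2$.

We use two standard facts. First, if $p>e+1$, the difference of two distinct points of a residue class is not torsion. Indeed, it lies in the kernel of reduction of the N\'eron model, which is then torsion-free. This settles (a) and (b) for $r=0$, so in these cases we assume $r\ge1$. Second, the image of an open disc under a map to a curve of positive genus lies in an open disc \cite[Section 4.5]{Ber}.

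Suppose that Theorem \ref{T:local} fails. In cases (a), (b), (c) respectively, put
\[
n=\left\lceil\frac r{\gamma-1}\right\rceil+1,\qquad n=r+1,\qquad n=2 .
\]
In each case $n\ge2$. After deleting points we may assume that $\#S-\#\red(S)=r+n$. The divisors supported on $S$ with degree zero on each residue class form a free group of rank $r+n$. So there are $n$ independent principal divisors among them. Replace $S$ by the union of their supports. We are then in the setting of Subsection \ref{ss:logs}, with
\[
N\le r+n .
\]

By Lemma \ref{L:exist}, these divisors and the constants give a space $L$ of logarithms of dimension $n+1$. Let $\pi\colon X\to X'$ be the map of Theorem \ref{T:CS}, and let $D$ be its degree. Then $\gamma\le D\le G$. This is a contradiction in case (c).

Let $S'$ be the set of poles of the differentials on $X'$ whose pullbacks are the $df$, for $f\in L$. Then $S=\pi^{-1}(S')$. Consider the matrix with entries
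\[
k_{iQ}=\sum_{P\in S_i,\ \pi(P)=Q}e_P\qquad(1\le i\le s,\ Q\in S').
\]
It has no zero row, and each column sums to $D$. The residues of $df$ sum to zero on each $S_i$, so taking residues on $X'$ embeds $L/\Cp$ in the kernel of this matrix. Hence, if $\mathcal B\subset S'$ indexes a basis of the column space, then
\begin{equation}\label{e:basis}
\#S'-\#\mathcal B\ge n .
\end{equation}

\begin{proposition}\label{P:b}
If $p>e+1$, then $N\ge2n$.
\end{proposition}

\begin{proof}
We first show that no $S_i$ contains two points $P\ne P'$ with $e_P=e_{P'}=D$. If $X'=\PP^1$, then $D(P-P')$ would be principal, contrary to the first fact above. Otherwise $\pi$ is given on $B_i$ by an analytic function $z$. Centering the coordinates at $P$ and $\pi(P)$, we have $z=t^Du$ with $u$ a unit on $B_i$. So $\theta z/z=D+\sum_{j\ge1}c_jt^j$ with $v(c_j)\ge0$, and this series has at most $v(D)$ zeros with $v(t)\ge1$. It vanishes to order $D-1$ at $P'$. But $v(D)<D-1$, since $D\ge2$ and $e<p-1$.

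The columns of the totally ramified fibers are therefore multiples of distinct unit vectors, and we can include them all in $\mathcal B$. As no row is zero, each $S_i$ contains a point above $\mathcal B$. By \eqref{e:basis},
\[
N=\#S-s\ge\sum_{Q\in S'\setminus\mathcal B}\#\pi^{-1}(Q)\ge2n .\qedhere
\]
\end{proof}

In case (b) we have $N\le2r+1<2n$, so this case is proved.

\begin{proposition}\label{P:a}
In case (a), $N\ge D(n-1)+2$.
\end{proposition}

\begin{proof}
Here $N\le2r+1\le p-2e$, so Lemma \ref{L:valence} holds with $d=N$. Fix an irrational $a\in(\frac16,\frac12)$. Let $\Delta_i=B_i\cap\{\rho>a\}$, and let $m_i$ be the local degree of $\pi$ at $\zeta_i(a)$.

A thin annulus around $\zeta_i(a)$ is a cover of degree $m_i$ of an annulus in $X'$. Each $f\in L$ descends to the latter, because $f-m_i^{-1}\pi^*\Tr f$ has zero differential. Some nonzero $f\in L$ descends to a function with a zero of order at least $n$, and then $f$ has at least $m_in$ zeros. Thus
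\[
m_i\le N/n<p .
\]

On $B_i$ the map $\pi$ is given by a meromorphic function $z$, using a coordinate on $\PP^1$ or on a disc containing $\pi(B_i)$. Choose the coordinate so that the dominant term of $z$ at $\zeta_i(a)$ is a multiple of $t^{m_i}$. Let $k_i$ be the number of poles of $z$ in $\Delta_i$; it is $0$ if $g(X')>0$. In $\Delta_i$, each value $c$ with $|c|<|z|_{\zeta_i(a)}$ has $k_i+m_i$ preimages, and every other point of $X'$ has $k_i$ preimages. Since $p\nmid m_i$, the dominant exponent of $dz/dt$ is $m_i-1$. So
\begin{equation}\label{e:RH}
\sum_{P\in\Delta_i}(e_P-1)=2k_i+m_i-1 .
\end{equation}

Put $\kappa_i=\max_{Q\in S'}k_{iQ}$ and $\Ram_i=\sum_{P\in S_i}(e_P-1)$. We claim that
\begin{equation}\label{e:ram}
\Ram_i\le\kappa_i+k_i-1 .
\end{equation}
If $\kappa_i=k_i+m_i$, this follows from \eqref{e:RH}. Otherwise $k_{iQ}=k_i\ge1$ for all $Q$, so $X'=\PP^1$ and $S'$ lies in the disc $\Delta'=\{|z|>|z|_{\zeta_i(a)}\}$. From $N_i+1=k_i\#S'-\Ram_i$, $\#S'\ge n+1$ and \eqref{e:RH}, we get
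\[
k_i(n-1)\le N+N/n .
\]
For $n=2$ this gives $k_i\le\frac32(r+2)<p$, and for $n\ge3$ it gives $k_i<N<p$. So all local degrees of the degree $k_i$ cover $\Delta_i\cap\pi^{-1}(\Delta')\to\Delta'$ are prime to $p$. The source is a union of discs with holes. Count the zeros of $d(1/z)/dt$ on it. An outer boundary point of local degree $l$ contributes $l-1$, and an inner one contributes $l+1$. These degrees sum to $k_i$, and at least one boundary point is outer. Hence $\Ram_i\le2k_i-2$, which proves \eqref{e:ram}.

Each row of the matrix takes at most two values. The row space contains $(1,\dots,1)$, so it contains each row minus its minimum. A nonzero vector in the row space cannot vanish on $\mathcal B$. So each row attains its maximum on $\mathcal B$, and
\[
\sum_i\kappa_i\le D\,\#\mathcal B .
\]
By Theorem \ref{T:CS}, $\pi$ is ramified at a point outside all the $\Delta_i$. The fiber through this point has at least $k_i$ points in each $\Delta_i$, counted with multiplicity. So $\sum k_i\le D-2$. Combining these bounds with \eqref{e:ram} and \eqref{e:basis}, we obtain
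\[
N=D\,\#S'-\sum_i(\Ram_i+1)\ge D(\#S'-\#\mathcal B)-(D-2)\ge D(n-1)+2 .\qedhere
\]
\end{proof}

In case (a) we now have $r+n\ge\gamma(n-1)+2$, that is, $r>(\gamma-1)(n-1)$. This contradicts the choice of $n$. The proofs of Theorems \ref{T:local} and \ref{T:main} are complete.

\section{Examples}\label{S:examples}

\begin{example}[The local bound is optimal]\label{E:sharp}
Let $r\ge1$ and $\gamma\ge2$, let $p>\max(\gamma,2r+2)$, and let $g$ be sufficiently large. We work over a large enough finite unramified extension of $\Q_p$.

The polynomial $z=t^{\gamma-1}(t-1)$ has a critical point at $t_0=(\gamma-1)/\gamma$ which is simple modulo $p$. So $w=\sqrt{z-z(t_0)}$ is a parameter on the residue disc of $t_0$. Choose units $c_1,\dots,c_{2g}$ with distinct reductions, and let $X_0$ be the curve
\[
y^2=u\prod_{i=1}^{2g}(u-p^2c_i).
\]
The part of $X_0$ where $0<v(u)<2$ is an annulus with parameter $\sqrt u$. Remove the closed disc $\{v(w)\ge1\}$ from $\PP^1$, and glue in the part of $X_0$ where $v(u)>0$ by setting $w=\sqrt u$. The result is a smooth proper curve $X$ of genus $g$. It has good hyperelliptic reduction, and what remains of $\PP^1$ is a single residue disc $B$.

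The function $z$ extends to $X$ as $z(t_0)+u$, and it has degree $\gamma$. Its monodromy group is transitive and contains a $(\gamma-1)$-cycle, so it is primitive. Any map of degree less than $\gamma$ from $X$ therefore generates the function field together with $z$. For large $g$, the classical Castelnuovo--Severi inequality \cite[Theorem 3.11.3]{Sti} shows that the target of such a map has genus greater than $G$. So the invariant of Theorem \ref{T:main} equals $\gamma$, and so does the gonality.

Put $n=\lceil r/(\gamma-1)\rceil$. Take the fibers of $z$ over $0$, over $\infty$, and over $n-1$ distinct units not congruent to $z(t_0)$. They consist of $\gamma(n-1)+3$ points of $B$, with $n$ independent relations among them. Their differences thus generate a group of rank at most $r_0=(\gamma-1)(n-1)+1\le r$. Adding $r-r_0$ further points of $B$ gives a set $S$ whose differences have rank at most $r$, and
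\[
\#S-\#\red(S)=r+\left\lceil\frac r{\gamma-1}\right\rceil .
\]
This is equality in case (a) of Theorem \ref{T:local}. The choices $\gamma=2$ and $\gamma>G$ give equality in (b) and (c).
\end{example}

\begin{example}[Small genus and $p=3$]\label{E:three}
The genus $2$ curve $y^2=x^5-x+1$ has good reduction at $3$. Let $F_0$ and $F_1$ be the integrals of $dx/y$ and $x\,dx/y$ from $P_0=(0,1)$, as power series in $x$. Since $1/y=1+x/2+\cdots$, we have
\[
F_0(3u)/3\equiv u,\qquad F_1(3u)/9\equiv(u^2+u^3)/2\pmod3
\]
in $\Z_3\langle u\rangle$. The equation $F_0(3u')=3F_0(3u)$ defines $u'\in3\Z_3\langle u\rangle$. Then
\[
\frac{F_1(3u')-3F_1(3u)}{27}\equiv-\frac{u^2+u^3}2\pmod3,
\]
and by Hensel's lemma the left side has a root $u\equiv-1$ in $\Z_3$.

Let $P_1$ and $P_2$ be the points with $x=3u$ and $x=3u'$ in the residue class of $P_0$. The abelian logarithm is injective on the kernel of reduction, so $[P_2-P_0]=3[P_1-P_0]$. The three points and their hyperelliptic conjugates form a set $S$ which satisfies the rank hypothesis of Theorem \ref{T:local} with $r=1<g$. But $\#S-\#\red(S)=4>2r$.
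\end{example}

\subsection{Remarks on obtaining better bounds}

The examples leave the size of $G$ open. Our value is doubly exponential because Proposition \ref{P:double} iterates a polynomial bound once for each boundary term. We do not know whether $G(r,1)$ can be taken polynomial in $r$.

\end{document}
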